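\documentclass[leqno,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{MainTh}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Question}[Th]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mob}{\boldsymbol{\mu}}
\newcommand{\lio}{\boldsymbol{\lambda}}
\newcommand{\bfu}{\boldsymbol{u}}
\newcommand{\dist}{\operatorname{dist}}

\title{M\"obius disjointness for diffeomorphisms\\ of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

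\begin{document}
\maketitle

\begin{abstract}
Sarnak's conjecture states that zero topological entropy implies M\"obius
disjointness. The converse is known to hold for smooth surface diffeomorphisms
and to fail for subshifts. We prove that it fails for smooth systems: every
closed manifold of dimension at least~$4$ carries $C^\infty$ diffeomorphisms of
arbitrarily large entropy that are M\"obius disjoint. The convergence is uniform
in the starting point, it is faster than any power of $1/\log N$ for Lipschitz
observables, and every orbit satisfies a prime number theorem. We also construct
a volume-preserving M\"obius disjoint diffeomorphism of $\T^6$ with positive
entropy. In the opposite direction, we show unconditionally that the Cartesian
square of a homeomorphism of positive entropy is never M\"obius disjoint.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Sarnak's conjecture and its converse}
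A homeomorphism $T$ of a compact metric space $X$ is \emph{M\"obius disjoint} if
\begin{equation}\label{eq:sarnak}
\frac1N\sum_{n\le N}\mob(n)f(T^nx)\longrightarrow0
\qquad\text{for all }f\in C(X)\text{ and all }x\in X,
\end{equation}
where $\mob$ is the M\"obius function. Sarnak \cite{Sa} conjectured that this
holds whenever the topological entropy of $T$ is zero. The conjecture follows
from the Chowla conjecture. Its logarithmic form for uniquely ergodic systems is
a theorem of Frantzikinakis and Host \cite{FH}. More recently, the two-point
Chowla conjecture was treated in \cite{OA}, and all orders were announced in the
preprint \cite{Vo}.\footnote{We have not checked these two preprints, and nothing
below depends on them.}

This paper concerns the other implication: does \eqref{eq:sarnak} force zero
entropy? El Abdalaoui, Ku\l aga-Przymus, Lema\'nczyk and de la Rue \cite{AKLR}
introduced the strong MOMO property, a strengthening of \eqref{eq:sarnak} in which
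the orbit may be replaced by another one at increasingly rare times. Under the
Chowla conjecture, they showed that this property, taken relative to the Liouville
function $\lio$, characterizes zero entropy; see also \cite{KKLR}. Property
\eqref{eq:sarnak} itself does not. Sarnak \cite{Sa} mentions an unpublished
example of Bourgain, and Downarowicz and Serafin \cite{DS1,DS2} constructed
M\"obius disjoint subshifts of positive entropy.

\paragraph{Smooth viewpoint}
These subshifts are obtained by deleting the orbits that correlate with $\mob$.
On a closed manifold no orbit can be deleted, and the known results point the
other way. A horseshoe correlates with $\mob$, so by Katok's theorem \cite{Kat} a
$C^{1+\alpha}$ surface diffeomorphism of positive entropy is never M\"obius
disjoint (Karagulyan \cite{Kar}).

\begin{Question}\label{q:main}
Must a M\"obius disjoint $C^\infty$ diffeomorphism of a closed manifold have zero
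topological entropy?
\end{Question}

We show that the answer is negative in every dimension $d\ge4$.

\paragraph{Main result}
Write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$. For a bounded function
$\bfu\colon\N\to\C$, set
\[
\delta_{\bfu}(N):=\sup_{\beta\in\T}\ \max_{N'\le N}\
\Bigl|\frac1N\sum_{n\le N'}\bfu(n)e(n\beta)\Bigr|.
\]
This measures the correlation of $\bfu$ with rotations of the circle. For our
diffeomorphisms it is essentially the only source of correlation.

\begin{MainTh}
Let $M$ be a closed smooth manifold of dimension $d\ge4$, let $h>0$, and let $\cU$
be a countable family of bounded arithmetic functions. There exist $c>0$ and a
$C^\infty$ diffeomorphism $F$ of $M$ with $h_{\rm top}(F)\ge h$ such that, for
every $\bfu\in\cU$, every Lipschitz $f\colon M\to\C$ and all $N\ge3$,
\[
\sup_{x\in M}\Bigl|\frac1N\sum_{n\le N}\bfu(n)f(F^nx)\Bigr|
\ll_{\bfu,f}\ \delta_{\bfu}(N)^{1/3}+N^{-c/\log\log N}.
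\]
\end{MainTh}

\paragraph{Consequences: M\"obius function and primes}
By Davenport's theorem \cite{Da}, both $\delta_{\mob}(N)$ and $\delta_{\lio}(N)$
are $O_A((\log N)^{-A})$ for every $A$. The construction also controls sums over
primes.

\begin{Cor}\label{c:mob}
Every closed manifold $M$ of dimension at least $4$ carries $C^\infty$
diffeomorphisms $F$ of arbitrarily large topological entropy with the following
properties.
\begin{itemize}
\item[\rm(i)] $F$ is M\"obius and Liouville disjoint, uniformly in $x\in M$. For
Lipschitz $f$ and every $A>0$, the averages in \eqref{eq:sarnak} are
$O_{f,A}((\log N)^{-A})$.
\item[\rm(ii)] For all $f\in C(M)$ and all $x\in M$, the averages
$\frac1{\pi(N)}\sum_{p\le N}f(F^px)$ over the primes converge.
\end{itemize}
\end{Cor}

\paragraph{Volume-preserving systems}
The diffeomorphisms above are dissipative, but preservation of volume does not
restore the converse.

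\begin{Th}\label{t:vol}
There are volume-preserving $C^\infty$ diffeomorphisms of $\T^6$, of arbitrarily
large topological entropy, that are M\"obius and Liouville disjoint.
\end{Th}

\paragraph{A converse that holds}
The situation changes when two orbits are observed together. The next result needs
neither smoothness nor any arithmetic conjecture. Its proof is short, but we do
not know a reference for it.

\begin{Th}\label{t:square}
Let $\bfu$ be bounded with $\limsup_N\frac1N\sum_{n\le N}|\bfu(n)|>0$, and let $T$
be a homeomorphism of a compact metric space $X$ with positive topological
entropy. Then there are $f\in C(X)$ and $x,x'\in X$ such that
\[
\limsup_{N\to\infty}\Bigl|\frac1N\sum_{n\le N}\bfu(n)f(T^nx)f(T^nx')\Bigr|>0.
\]
\end{Th}

Thus, in Corollary~\ref{c:mob}, $F$ is M\"obius disjoint and $F\times F$ is not.
If Sarnak's conjecture holds, then $T$ has zero entropy if and only if $T\times T$
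is M\"obius disjoint.

\paragraph{Moving orbits and the method}
We first construct a subshift $K$ of positive entropy whose points are
uncorrelated with the functions of $\cU$ on short windows, after centering. The
random block construction follows the scheme of \cite{DS1,DS2} and of
Grillenberger \cite{Gr}. We then place $K$ inside a horseshoe of a diffeomorphism
$y\mapsto Ty$. The difficulty is to get rid of the other orbits of the horseshoe.

A natural attempt is to add a coordinate $t$ evolving by $t\mapsto t+t^2+g(y)$,
where $g\ge0$ is smooth and vanishes exactly on $K$, and to switch $T$ off when
$|t|$ is large.\footnote{Removing invariant sets by a drift is an old device,
going back at least to Wilson \cite{Wi}. We recall that it has also been used
recently in connection with Katok's conjecture on intermediate entropies. We claim
no novelty for it.} This removes the unwanted invariant measures, but it leaves
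unwanted orbits. A point may pass infinitely often from one orbit of $K$ to
another, with small errors that are compensated in advance by a negative initial
value of $t$. Such points are moving orbits in the sense of \cite{AKLR}, and the
results of that paper explain why they cannot be ignored in positive entropy.

We therefore multiply $t$ at each step by $e^{a(\theta)}$, where $a$ is a smooth
cocycle over a Liouville rotation, of the type used by Furstenberg \cite{Fu}. Its
Birkhoff sums lie, at most times, at the bottom of a deep valley. An error made at
such a time is strongly amplified both in the future and in the past, so no choice
of the initial value can compensate for it. As a result, \emph{every} surviving
orbit follows $K$ on long windows covering almost all times
(Proposition~\ref{p:key}). For Theorem~\ref{t:vol}, we combine this with the mirror
symmetry of Wilson's plug, in a divergence-free form as in G.~Kuperberg \cite{Ku}.

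\paragraph{What remains open}
We prove nothing new about the zero entropy direction of Sarnak's conjecture, and
our answer to Question~\ref{q:main} misses one dimension.

\begin{Question}
Is there a M\"obius disjoint $C^\infty$ diffeomorphism of positive entropy in
dimension $3$? Is there one, in any dimension, that is real-analytic, or minimal?
\end{Question}

\section{A subshift that is uncorrelated on short windows}

From now on we normalize the functions of $\cU$ so that $|\bfu|\le1$, and extend
them by zero to $\Z$. Fix an integer $b\ge2$ and $\lambda\in(0,1)$. Let $S$ be the
shift on $\Sigma:=\{1,\dots,b\}^{\Z}$. Let $\cH$ be the set of functions
$\varphi\colon\Sigma\to\C$ such that $|\varphi|\le1$ and
$|\varphi(\omega)-\varphi(\omega')|\le\lambda^k$ whenever $\omega$ and $\omega'$
agree on $[-k,k]$. The letter $c$ denotes positive constants that may depend on
$b$ and $\lambda$ and may change from line to line.

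\begin{Prop}\label{p:subshift}
There are a subshift $K\subset\Sigma$ with $h_{\rm top}(K)\ge\log b-\frac12$ and
an invariant probability measure $\nu$ on $K$ such that, for each $\bfu\in\cU$ and
both signs,
\begin{equation}\label{eq:window}
\sum_{0\le i<m}\bfu(n+i)\,e(i\beta)
\Bigl(\varphi(S^{\pm i}\omega)-\int\varphi\,d\nu\Bigr)\ll_{\bfu}m^{1-c}.
\end{equation}
The estimate is uniform in $\varphi\in\cH$, $\omega\in K$, $\beta\in\T$, $m\ge1$
and $0\le n\le\exp(m^{1/200})$.
\end{Prop}

\subsection{Construction}
Adding the constant function if necessary, write $\cU=\{\bfu_0,\bfu_1,\dots\}$
with $\bfu_0=1$ on $\N$. We define non-empty sets $\cA_j$ and $\cB_j$ of words of
lengths $N_j$ and $N_j+1$ respectively, called the words of level $j$. At level
$0$ we take all words, with $N_0$ large in terms of $b$.

Suppose that level $j$ is defined, and write $N=N_j$. A \emph{group} with offset
$o\in\{0,\dots,N-1\}$ is a concatenation of $o$ words of $\cB_j$, then $N^2$ words
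of $\cA_j$, then $N-o$ words of $\cB_j$. Its length is always
\[
G:=N^3+N^2+N.
\]
A random group is obtained by choosing the offset and all the words independently
and uniformly.

Let $k$ be the largest integer with $b^{2k+1}\le\sqrt N$. Number the positions of
a group from $0$, and call $i$ \emph{inner} if $2N^2\le i<N^3-N^2$. At most $5N^2$
positions are not inner. The run of $\cA_j$-words starts at $o(N+1)<N^2$ and has
length $N^3$, so it contains $[i-k,i+k]$ for every inner $i$. The place of $i$ in
this run is congruent to $i-o$ modulo $N$. This residue is uniformly distributed
and independent of the words. Hence the word seen in $[i-k,i+k]$ has a law $\pi_j$
that does not depend on the inner position $i$.

A \emph{body} is a concatenation of $r:=N^4$ groups. Let $I$ be the set of its
positions that are inner in their group. For $i\in I$ and a word $w$ of length
$2k+1$, set
\[
\xi_i^w:=\mathbf 1\{\text{the body reads $w$ on }[i-k,i+k]\}-\pi_j(w).
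\]
Call the body \emph{good} if
\begin{equation}\label{eq:test}
\Bigl|\sum_{i\in I}\bfu_l(n\pm i)\,e(i\beta)\,\xi_i^w\Bigr|\le\frac{rG}{N}
\end{equation}
for both signs and for all $w$, all $l\le j$, all integers $|n|\le e^N$ and all
$\beta\in N^{-16}\Z/\Z$.

Choose the $r$ groups independently at random. Each sum in \eqref{eq:test} is then
a sum of $r$ independent centered variables bounded by $G$. By Hoeffding's
inequality, applied to the real and imaginary parts, \eqref{eq:test} fails with
probability at most $4\exp(-r/4N^2)=4\exp(-N^2/4)$. If $N_0$ is large, there are
at most $e^{2N}$ conditions, and a random body is good with probability at
least~$\frac12$.

Let $\cA_{j+1}$ consist of the good bodies followed by a word of $\cA_j$, and let
$\cB_{j+1}$ consist of the good bodies followed by a word of $\cB_j$. Thus
\[
N_{j+1}=rG+N\in[N_j^7,N_j^8].
\]
Let $K_j$ be the subshift of all bi-infinite concatenations of words of level $j$.
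These subshifts are non-empty and decreasing. Put $K:=\bigcap_jK_j$, and let $\nu$
be any invariant probability measure on $K$.

\subsection{Proof of Proposition~\ref{p:subshift}}
We first bound the entropy. For some choice of the offsets and of the
$\cB_j$-words in a body, at least half of the choices of the $\cA_j$-words give a
good body. Therefore $|\cA_{j+1}|\ge\frac12|\cA_j|^{rN^2}$, and
$h_j:=N_j^{-1}\log|\cA_j|$ satisfies
\[
h_{j+1}\ge\Bigl(1-\frac2{N_j}\Bigr)h_j-\frac1{N_j}.
\]
Since $h_0=\log b$, we have $h_j\ge\log b-\frac12$ for all $j$ if $N_0$ is large.
Now $h_{\rm top}(K_j)\ge h_j$, and the entropy of a decreasing intersection of
subshifts is the limit of their entropies. This gives the required bound.

Let $\varphi\in\cH$, and keep the notation of level $j$. There is a function
$\varphi_j$ of the coordinates in $[-k,k]$ with $|\varphi_j|\le1$ and
$|\varphi-\varphi_j|\le\lambda^k\ll N^{-c}$. Set
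$M_j(\varphi):=\sum_w\varphi_j(w)\pi_j(w)$. Suppose that a word of level $j+1$
occupies an interval $W$ of $\omega$, with first position $p$. If $l\le j$ and
$|n\pm p|\le e^N$, then for every $\beta\in\T$,
\begin{equation}\label{eq:word}
\sum_{x\in W}\bfu_l(n\pm x)\,e(x\beta)\bigl(\varphi(S^x\omega)-M_j(\varphi)\bigr)
\ll N_{j+1}N^{-c}.
\end{equation}
Indeed, write $x=p+i$ and factor out $e(p\beta)$. Discarding the positions
$i\notin I$ and rounding $\beta$ to a multiple of $N^{-16}$ costs $O(N_{j+1}/N)$.
Replacing $\varphi$ by $\varphi_j$ costs $O(N_{j+1}\lambda^k)$. The bracket then
equals $\sum_w\varphi_j(w)\xi_i^w$, and we apply \eqref{eq:test} to each of the at
most $\sqrt N$ words $w$.

To prove \eqref{eq:window} for $\bfu_l$, we may assume that $m$ is large in terms
of $l$. Take the largest $j$ with $N_{j+1}\le\sqrt m$. Then
$N_j^{64}\ge N_{j+2}>\sqrt m$, so $N_j\ge m^{1/128}$, $j\ge l$ and
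$n+m\le e^{N_j}$. Cut $\omega\in K\subset K_{j+1}$ into words of level $j+1$, and
apply \eqref{eq:word} to the words contained in $[0,m)$, or in $(-m,0]$ for the
minus sign. The incomplete words at the ends contribute $O(\sqrt m)$. We obtain
\eqref{eq:window} with $M_j(\varphi)$ in place of $\int\varphi\,d\nu$.

Finally, integrate this estimate with respect to $\nu$ in the case $l=0$, $n=1$,
$\beta=0$. It gives $|M_j(\varphi)-\int\varphi\,d\nu|\ll m^{-c}$, and
\eqref{eq:window} follows.\qed

\section{Smooth realization}

\subsection{A cocycle with deep valleys}
Given $\alpha,\theta\in\T$ and $a\colon\T\to\R$, define $(s_n)_{n\in\Z}$ by
$s_0=0$ and $s_{n+1}-s_n=a(\theta+n\alpha)$. We write $\|x\|$ for the distance
from $x$ to $\Z$.

\begin{Lemma}\label{l:valley}
There are an irrational $\alpha$ and a function $a\in C^\infty(\T)$ with
$|a|\le\frac13$ having the following property. For each large $N$ there is
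$Q=Q(N)$, with
\[
N^{c/\log\log N}\le Q\le\sqrt N,
\]
such that for every $\theta$ and all but $O(NQ^{-1/8})$ integers $k\in[-N,N]$, one
can find integers $k^-\in[k-Q,k)$ and $k^+\in(k,k+Q]$ satisfying
\begin{equation}\label{eq:valley}
s_{k^-}-s_k\ge Q^{1/4}\qquad\text{and}\qquad s_{k^+}-s_k\ge Q^{1/4}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $q_j:=2^{j!}$, so that $q_{j+1}=q_j^{j+1}$, and let $\alpha:=\sum_{j\ge1}1/q_j$.
Then $q_j\alpha\equiv\beta_j\pmod 1$, where
$q_j/q_{j+1}\le\beta_j\le2q_j/q_{j+1}$. Set
\[
a(\theta):=\sum_{j\ge j_0}q_{j+1}^{1/2}
\bigl(\cos2\pi q_j(\theta+\alpha)-\cos2\pi q_j\theta\bigr).
\]
The $C^r$ norm of the $j$-th term is $O_r(q_j^{r+1}q_{j+1}^{-1/2})$. Hence $a$ is
smooth, and $|a|\le\frac13$ if $j_0$ is large.

Given $N$, take the largest $j$ with $q_{j+1}\le\sqrt N$, and put $Q:=q_{j+1}$. We
have $Q^{j+2}>\sqrt N$ and $j\ll\log\log N$, which gives the lower bound on $Q$.
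Write $\zeta_k:=q_j\theta+k\beta_j$. If $|k'-k|\le Q$, then
\[
s_{k'}-s_k=Q^{1/2}(\cos2\pi\zeta_{k'}-\cos2\pi\zeta_k)+O(Q^{1/(2j+2)}).
\]
Indeed, each term of the series telescopes along the orbit. The terms of index
less than $j$ contribute $O(q_j^{1/2})$. Those of index greater than $j$ contribute
$O(Q\,q_{j+1}q_{j+2}^{-1/2})=O(1)$.

The number of $k\in[-N,N]$ with $\|\zeta_k\|<Q^{-1/8}$ is
\[
\ll(N\beta_j+1)(Q^{-1/8}\beta_j^{-1}+1)\ll NQ^{-1/8}.
\]
For every other $k$, we have $1-\cos2\pi\zeta_k\ge8\|\zeta_k\|^2\ge8Q^{-1/4}$.
Since $Q\beta_j\ge2$, each of the intervals $[k-Q,k)$ and $(k,k+Q]$ contains an
integer $k'$ with $\|\zeta_{k'}\|\le\beta_j$. For such $k'$,
\[
s_{k'}-s_k\ge8Q^{1/4}-O(Q^{1/2}\beta_j^2)-O(Q^{1/(2j+2)})\ge Q^{1/4}
\]
when $N$ is large.
\end{proof}

\subsection{Surviving orbits follow the subshift}
Let $D\ge2$. Smale's horseshoe with $b$ branches \cite{Sm} provides a smooth
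isotopy $(T_r)_{0\le r\le1}$ of $\R^D$, supported in the closed unit ball, with
$T_0=\mathrm{Id}$ and with the following property for $T:=T_1$. There are
$\lambda\in(0,1)$ and a continuous injection $\iota$ of $\Sigma$ into the unit ball
such that $T\circ\iota=\iota\circ S$ and
\[
|\iota(\omega)-\iota(\omega')|\ll\lambda^k
\quad\text{whenever $\omega,\omega'$ agree on }[-k,k].
\]
For $D=2$ the isotopy can be taken area-preserving.\footnote{For $D>2$, use the
planar isotopy in the first two coordinates, multiply its time parameter by a bump
function of the remaining coordinates, and rescale.} We apply
Proposition~\ref{p:subshift} with this $\lambda$, and put $\Lambda:=\iota(K)$.

For $i\ge0$, mollification gives a smooth function $g_i\colon\R^D\to[0,1]$ that
vanishes on $\Lambda$, equals $1$ where $\dist(\cdot,\Lambda)\ge2^{-i}$, and
satisfies $\|g_i\|_{C^r}\ll_r2^{ir}$. Then $g:=\sum_{i\ge0}2^{-i^2}g_i$ is smooth,
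non-negative and zero on $\Lambda$. Moreover,
\begin{equation}\label{eq:g}
\dist(y,\Lambda)\ge2^{-i}\ \Longrightarrow\ g(y)\ge2^{-i^2}\qquad(i\ge0).
\end{equation}

\begin{Prop}\label{p:key}
Let $N$ be large, and let $J$ be an interval of integers contained in $[1,N]$ or
in $[-N,-1]$. Let $(y_n,\theta_n,t_n)_{n\in J}$ be points of
$\R^D\times\T\times[-2,2]$ such that, whenever $n,n+1\in J$,
\begin{equation}\label{eq:survive}
y_{n+1}=Ty_n,\qquad\theta_{n+1}=\theta_n+\alpha,\qquad
d_n:=t_{n+1}-e^{a(\theta_n)}t_n\ge\tfrac13g(y_n).
\end{equation}
\begin{itemize}
\item[\rm(i)] For all but $O(NQ^{-1/8})$ elements $n$ of $J$, we have
$|t_n|+d_n\ll\exp(-Q^{1/4})$.
\item[\rm(ii)] Let $\bfu\in\cU$, let $f$ be a bounded Lipschitz function on
$\R^D\times\T$, and set $\bar f(\theta):=\int f(\iota(\omega),\theta)\,d\nu(\omega)$.
Then
\[
\sum_{n\in J}\bfu(|n|)\bigl(f(y_n,\theta_n)-\bar f(\theta_n)\bigr)
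\ll_{\bfu,f}N^{1-c/\log\log N}.
\]
\end{itemize}
The implied constants do not depend on $J$ or on the sequence of points.
\end{Prop}

\begin{proof}
Write $\theta_n=\theta+n\alpha$. Call $k\in J$ \emph{regular} if
$[k-Q,k+Q]\subset J$ and \eqref{eq:valley} holds for some $k^\pm$ as in
Lemma~\ref{l:valley}. Since $Q\le\sqrt N$, all but $O(NQ^{-1/8})$ elements of $J$
are regular.

Let $k$ be regular and put $\eta:=\exp(-Q^{1/4})$. As $d_n\ge0$, the sequence
$e^{-s_n}t_n$ is non-decreasing on $J$. Comparing its values at
$k^-<k<k+1\le k^+$, and using $|t_{k^\pm}|\le2$, we get
\[
-2\eta\le t_k\le e^{-a(\theta_k)}t_{k+1}\le2\eta.
\]
This proves (i).

It also follows that $g(y_k)\ll\eta$. By \eqref{eq:g}, there is $\omega\in K$ with
$|y_k-\iota(\omega)|\le2^{-\lfloor Q^{1/8}\rfloor}$. Let
$m:=\lfloor Q^{1/10}\rfloor$. Since $T$ is Lipschitz and $Q$ is large,
\begin{equation}\label{eq:shadow}
|y_{k+i}-\iota(S^i\omega)|\le1/m\qquad(0\le i<m).
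\end{equation}
Taking a Fej\'er mean of degree $L$ in the second variable, write
\[
f(\iota(\omega),\theta)=\sum_{|l|\le L}\varphi_l(\omega)e(l\theta)+O(L^{-1/2}).
\]
Each $\varphi_l$ is an $O_f(1)$ multiple of an element of $\cH$. The lower bound
on $Q$ gives $N\le\exp(m^{1/200})$, so \eqref{eq:window} applies to each
$\varphi_l$. If $J$ is negative, we read the window from right to left and use the
minus sign there. Together with \eqref{eq:shadow}, this yields
\[
\sum_{k\le n<k+m}\bfu(|n|)\bigl(f(y_n,\theta_n)-\bar f(\theta_n)\bigr)
\ll1+mL^{-1/2}+Lm^{1-c}.
\]
For $L=\lceil m^{2c/3}\rceil$, the right-hand side is $O(m^{1-c/3})$.

Now select windows $[k,k+m)$ from left to right, starting each at the first regular
time not yet covered. They are disjoint, they lie in $J$, and they cover all
regular times. The sum in (ii) is therefore $O(Nm^{-c/3}+NQ^{-1/8})$, which proves
(ii).
\end{proof}

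\subsection{Proof of the Main Theorem}\label{s:main}
Take $D=d-2$, and choose $b$ with $\log b-\frac12\ge h$. We work on
$\R^D\times\T\times\R$, with coordinates $(y,\theta,t)$. Choose smooth compactly
supported functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\sigma(t)=1$ for $|t|\le2$, and $\sigma(t)=0$ for $|t|\ge4$;
\item $\chi(y,t)=1$ for $|y|\le2$, $|t|\le4$;
\item $\kappa(y,t)=1$ on the support of $\chi$.
\end{itemize}
Let $F_1$ be the time-one map of the vector field
\begin{equation}\label{eq:field}
\chi(y,t)\bigl(t^2+a(\theta)t+g(y)\bigr)\,\partial_t,
\end{equation}
and set
\[
F_2(y,\theta,t):=(T_{\sigma(t)}y,\theta,t),\qquad
F_3(y,\theta,t):=(y,\theta+\kappa(y,t)\alpha,t).
\]
Then $F:=F_3\circ F_2\circ F_1$ is a compactly supported $C^\infty$
diffeomorphism. Since $\T\times\R$ embeds in the plane, we can regard
$\R^D\times\T\times\R$ as an open subset of $M$, and we extend $F$ by the
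identity. The set $\Lambda\times\T\times\{0\}$ is invariant, and on it $F$ is the
product of $T$ and the rotation by $\alpha$. Hence $h_{\rm top}(F)\ge h$.

We now describe the orbit $(y_n,\theta_n,t_n)_{n\ge0}$ of an arbitrary point. Call
an interval of times \emph{quiet} if on it $y_n$ is constant, $t_n$ is
non-decreasing, and $\theta_n$ is an arithmetic progression. Call it \emph{active}
if on it $|t_n|\le2$ and \eqref{eq:survive} holds. We claim that
\begin{equation}\label{eq:decomp}
\parbox{.82\textwidth}{apart from at most two times, every orbit consists of at
most two quiet intervals and at most one active interval.}
\end{equation}

If $\chi(y_0,t_0)=0$, then $F_1$ and $F_2$ fix every point of the orbit, so the
whole orbit is quiet. Otherwise the orbit stays in the invariant set $\{\chi>0\}$,
and $\theta_n=\theta_0+n\alpha$. If moreover $|y_0|\ge2$, then $y_n$ is constant
and $g(y_n)\ge1$ by \eqref{eq:g}. The field \eqref{eq:field} is then non-negative,
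and again the whole orbit is quiet.

In the remaining case, $|y_n|<2$ for all $n$. The field \eqref{eq:field} is
non-negative for $|t|\ge2$, and it is at least $2$ for $2\le|t|\le4$. Thus the
orbit can visit the regions
\[
t\le-4,\qquad-4<t<-2,\qquad|t|\le2,\qquad2<t<4,\qquad t\ge4
\]
only in this order, and it spends at most one step in each of the second and
fourth. The times spent in the first and the last form quiet intervals.

Suppose that $|t_n|\le2$ and $|t_{n+1}|\le2$. Then $y_{n+1}=Ty_n$. The trajectory
of \eqref{eq:field} from $t_n$ to $t_{n+1}$ is monotone, so it stays where
$\chi=1$, and it satisfies $\dot t\ge a(\theta_n)t+g(y_n)$. Integrating this
inequality gives
\[
t_{n+1}-e^{a(\theta_n)}t_n\ge e^{-1/3}g(y_n).
\]
So the times spent in the middle region form an active interval, and
\eqref{eq:decomp} is proved.

Let $f$ be Lipschitz and let $\bfu\in\cU$. We may assume that $N$ is large and
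$\delta_{\bfu}(N)>0$. On a quiet interval $J\subset[1,N]$, replace $f$ by its
Fej\'er mean of degree $L$ in $\theta$. Along the orbit, each coefficient is
bounded and has variation $O_f(1)$. Partial summation gives
\[
\sum_{n\in J}\bfu(n)f(y_n,\theta_n,t_n)\ll NL^{-1/2}+NL\,\delta_{\bfu}(N),
\]
which is $O(N\delta_{\bfu}(N)^{1/3})$ for $L=\lceil\delta_{\bfu}(N)^{-2/3}\rceil$.

On an active interval $J\subset[1,N]$, we use Proposition~\ref{p:key}(i) to replace
$t_n$ by $0$. Then we apply part (ii) to $f(\cdot,\cdot,0)$ and obtain
\begin{equation}\label{eq:reduce}
\sum_{n\in J}\bfu(n)f(y_n,\theta_n,t_n)
=\sum_{n\in J}\bfu(n)\bar f(\theta_0+n\alpha)+O\bigl(N^{1-c/\log\log N}\bigr).
\end{equation}
Since $\bar f$ is Lipschitz, the last sum is $O(N\delta_{\bfu}(N)^{1/3})$, as on a
quiet interval. All constants are independent of the orbit, so the theorem follows
from \eqref{eq:decomp}.\qed

\subsection{Proof of Corollary~\ref{c:mob}}
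Carry out the construction with $\cU$ consisting of $\mob$, $\lio$ and the
indicator function of the primes. Part (i) follows from the Main Theorem,
Davenport's estimate and the density of Lipschitz functions in $C(M)$.

For (ii), recall that for every $\beta\in\T$ and every $\psi\in C(\T)$, the
averages of $\psi(p\beta)$ over the primes $p\le N$ converge. This is Vinogradov's
theorem \cite{Vi} for irrational $\beta$, and the prime number theorem in
arithmetic progressions for rational $\beta$.

We may assume that $f$ is Lipschitz. By \eqref{eq:decomp}, the orbit of $x$ is
eventually quiet or eventually active. In the first case $(y_n,t_n)$ converges, and
the fact just recalled applies. In the second case we apply it to the main term of
\eqref{eq:reduce}, with $\bfu$ the indicator of the primes. The error term there is
$o(\pi(N))$.\qed

\subsection{Proof of Theorem~\ref{t:vol}}
Take $D=2$, $\cU=\{\mob,\lio\}$ and an area-preserving isotopy $(T_r)$. Outside
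the ball of radius $2$, the isotopy is the identity and $g$ is constant. We may
therefore regard $y$ as a point of $(\R/10\Z)^2$. Reparametrize the isotopy so that
it is stationary on $[0,\frac12]$ and near $1$. It is then generated by a
divergence-free field $Y_\tau(y)$ that is smooth in $\tau\in\T$. Choose a smooth
$\rho\colon\T\to[0,3]$, supported in $(0,\frac12)$, with $\int\rho=1$.

We define a flow on the six-dimensional torus with coordinates
\[
y\in(\R/10\Z)^2,\qquad\tau,\theta,z\in\T,\qquad t\in\R/20\Z.
\]
With $\sigma$ as in Section~\ref{s:main} and $0\le\tau<1$, set for $|t|\le5$
\[
V:=\sigma(t)\Bigl(t^2+\rho(\tau)\bigl(a(\theta-\alpha\tau)\,t+g(y)\bigr)\Bigr)
+1-\sigma(t).
\]
This function is smooth. Since $|\rho a|\le1$, we have $V\ge1$ for $|t|\ge2$. Put
$C:=1+\max V$ and $w(z):=1-\cos2\pi z$. On $\{|t|\le5\}$, consider the equations
\begin{gather*}
\dot y=\sigma(t)Y_\tau(y),\qquad\dot\tau=\sigma(t),\qquad
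\dot\theta=\sigma(t)\alpha,\\
\dot t=V+(C-V)\,w(z),\qquad
\dot z=-\frac{\sin2\pi z}{2\pi}\,\partial_tV.
\end{gather*}
The first line has zero divergence in $(y,\tau,\theta)$. In the second line,
$\partial_t\dot t=\cos(2\pi z)\,\partial_tV=-\partial_z\dot z$. So the field is
divergence-free. Note also that $\dot t\ge V+w(z)$.

Let $R$ be the reflection $t\mapsto10-t$, which leaves the other coordinates
unchanged. Its fixed set is $\{t=\pm5\}$. Extend the field to the whole torus by
requiring that $R$ carry it to its negative. For $4\le|t|\le5$, the field equals
$(1+(C-1)w(z))\partial_t$, so the extension is smooth. We obtain a
volume-preserving flow $(\Phi_r)$ with $R\circ\Phi_r=\Phi_{-r}\circ R$. Let
$F:=\Phi_1$.

The set $\{y\in\Lambda,\ \tau=z=t=0\}$ is $F$-invariant, and on it $F$ is the
product of $T$ and the rotation by $\alpha$. Hence
$h_{\rm top}(F)\ge\log b-\frac12$.

It remains to prove \eqref{eq:sarnak} for $\bfu\in\cU$, a Lipschitz $f$ and an
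arbitrary point $x$. If the flow orbit of $x$ is periodic, then $F$ acts on it as a
rotation, and Davenport's estimate applies. Suppose that it is not periodic. By
reversibility, an orbit that meets the fixed set of $R$ at two different times is
periodic. So the forward orbit of $x$ eventually stays in $\{|t|<5\}$ or in its
image under $R$. In the latter case, the backward orbit of $Rx$ eventually stays in
$\{|t|<5\}$, and $f(F^nx)=(f\circ R)(F^{-n}Rx)$.

It thus suffices to treat a forward or backward half-orbit that eventually stays
in $\{|t|<5\}$. Since $\dot t\ge1$ for $2\le|t|\le5$, it eventually stays in
$\{|t|\le2\}$, where $\dot\tau=1$. It then meets $\{\tau=0\}$ at the times $n-r_0$,
for some fixed $r_0\in[0,1)$. Let $(y_n,\theta_n,t_n)$ be its coordinates at time
$n-r_0$. During the following unit of time,
\begin{equation}\label{eq:flowineq}
\dot t\ge\rho(\tau)\bigl(a(\theta_n)t+g(y_n)\bigr)+w(z).
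\end{equation}
Therefore \eqref{eq:survive} holds, in the stronger form
\[
d_n\ge\frac13\Bigl(g(y_n)+\int_{n-r_0}^{n+1-r_0}w(z(r))\,dr\Bigr).
\]

By Proposition~\ref{p:key}(i), the quantities $t_n$, $t_{n+1}$ and $d_n$ tend to
zero in density. The function $z(r)$ is Lipschitz and $w$ vanishes only at $0$, so
$z(n)$ also tends to zero in density. By \eqref{eq:flowineq}, we have
$|t(n)|\ll|t_n|+|t_{n+1}|$. Hence the distance from the point at time $n$ to
\[
(y,\tau,\theta,z,t)=(T_{r_0}y_n,\ r_0,\ \theta_n+r_0\alpha,\ 0,\ 0)
\]
tends to zero in density. Up to a negligible error, the observable is therefore a
fixed Lipschitz function of $(y_n,\theta_n)$. Proposition~\ref{p:key}(ii) and
Davenport's estimate complete the proof.\qed

\section{Cartesian squares of positive entropy systems}

\begin{proof}[Proof of Theorem~\ref{t:square}]
We may assume that $|\bfu|\le1$. Sorting the values of $\bfu$ by quadrant, we find
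$E\subset\N$ such that
\[
\gamma:=\limsup_{N\to\infty}
\Bigl|\frac1N\sum_{n\le N,\ n\in E}\bfu(n)\Bigr|>0.
\]
By the variational principle, $T$ has an ergodic measure $\kappa$ of positive
entropy. By Sinai's factor theorem \cite{Si}, there is a Borel set $B$, with
$p:=\kappa(B)\in(0,1)$, such that the sets $T^{-n}B$, $n\in\Z$, are independent.
Call $(\mathbf 1_B(T^nx))_{n\in\Z}$ the name of $x$.

Let $(\varepsilon_n)_{n\in\Z}$ be independent Bernoulli variables of mean $p$. Set
$\varepsilon'_n:=\varepsilon_n$ for $n\in E$, and let $\varepsilon'_n$, $n\notin E$,
be new independent variables with the same law. Choose $x$ according to the
conditional measure of $\kappa$ given the name $(\varepsilon_n)$. Choose $x'$ in
the same way given $(\varepsilon'_n)$. Then each of $x$ and $x'$ has law $\kappa$.

Put $\varphi:=\mathbf 1_B-p$. The variables
$\varphi(T^nx)\varphi(T^nx')=(\varepsilon_n-p)(\varepsilon'_n-p)$ are bounded and
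independent, with means $p(1-p)\mathbf 1_E(n)$. By the strong law of large numbers,
almost surely
\[
\limsup_{N\to\infty}\Bigl|\frac1N\sum_{n\le N}
\bfu(n)\varphi(T^nx)\varphi(T^nx')\Bigr|=p(1-p)\gamma.
\]
Finally, choose $f\in C(X)$ with $|f|\le1$ and
$\|f-\varphi\|_{L^1(\kappa)}\le p(1-p)\gamma/4$. The pointwise ergodic theorem for
$|f-\varphi|$ holds almost surely at both $x$ and $x'$. So replacing $\varphi$ by
$f$ changes the upper limit by at most $p(1-p)\gamma/2$, and it stays positive.
\end{proof}

\end{document}
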